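\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{question}{Question}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GG}{\mathbb G}
\newcommand{\1}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\nn}{\mathsf n}
\newcommand{\ee}{\mathsf e}
\newcommand{\eq}{\mathrm{eq}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\cp}{cap}

\begin{document}
\title{Linear chemical distances for planar Gaussian free fields\\ and critical random walk loop soups}
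\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that level sets of the two-dimensional discrete Gaussian free field cross a macroscopic annulus by paths of linear length. At level $\lambda\geq0$, the shortest crossing exceeds $1+\epsilon$ times the width of the annulus only with probability $O(e^{-c\lambda^2})$. At every fixed level, and also for the critical random walk loop soup, a crossing this short exists with probability bounded away from zero. On the metric graph, the rescaled distance is tight given that it is finite. This answers a question of Ding and Li and removes the factor $(\log N)^{1/4}$ from a bound of Ding and Wirth. The proof plays a multiscale construction of paths against a renormalized exploration argument.
\end{abstract}

\section{Introduction}

Let $V_N\subset\Z^2$ be the $N\times N$ box with center $(0,0)$ or $(1/2,1/2)$, let $\partial V_N$ be its inner vertex boundary, and write $V_x=V_{\lfloor x\rfloor}$. The discrete Gaussian free field (GFF) $\eta_N$ is the centered Gaussian field on $V_N$ whose covariance is $\frac14$ times the Green's function of simple random walk killed on $\partial V_N$. For $\lambda\in\mathbb R$, let $D_{N,\lambda}$ be the graph distance, or chemical distance, in the subgraph induced by $\{v:\eta_N(v)\leq\lambda\}$. It is infinite between sets that this subgraph does not connect.

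Fix $0<\alpha<\beta<1$. We always assume that $N$ exceeds a constant $N_0(\alpha,\beta)$. Let $d_N=(\beta-\alpha)N/2+O(1)$ be the graph distance in $\Z^2$ between $\partial V_{\alpha N}$ and $\partial V_{\beta N}$.

\begin{theorem}\label{thm-gff}
For every $\epsilon>0$ there is $c=c(\alpha,\beta,\epsilon)>0$ such that for all $N$,
\begin{align}
\P\big(D_{N,\lambda}(\partial V_{\alpha N},\partial V_{\beta N})>(1+\epsilon)d_N\big)&\leq c^{-1}e^{-c\lambda^2}&&\text{for all }\lambda\geq0,\label{eq-main1}\\
\P\big(D_{N,\lambda}(\partial V_{\alpha N},\partial V_{\beta N})\leq(1+\epsilon)d_N\big)&\geq c\,e^{-\lambda^2/c}&&\text{for all }\lambda\in\mathbb R.\label{eq-main2}
\end{align}
\end{theorem}

\begin{remark}
No crossing is shorter than $d_N$. The Gaussian decay in \eqref{eq-main1} is also optimal: by \cite[Proposition 1.5]{BGL} and a Cameron--Martin shift, the distance is infinite with probability at least $ce^{-\lambda^2/c}$.
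\end{remark}

Next, let $\mathcal L_{1/2,N}$ be the loop soup of critical intensity $1/2$ for the walk that jumps across each edge at rate $1$ and is killed on $\partial V_N$ (see \cite{LeJan,DL}). Let $D_{\mathcal L_{1/2,N}}$ be the graph distance along the edges traversed by its loops.

\begin{theorem}\label{thm-soup}
For every $\epsilon>0$ there is $c=c(\alpha,\beta,\epsilon)>0$ such that for all $N$,
$$\P\big(D_{\mathcal L_{1/2,N}}(\partial V_{\alpha N},\partial V_{\beta N})\leq(1+\epsilon)d_N\big)\geq c.$$
\end{theorem}

Finally, extend $\eta_N$ to the edges by independent standard Brownian bridges of length $1$. This is the metric graph GFF of \cite{Lupu}. Fix $\lambda\in\mathbb R$. For $\alpha<\gamma<1$, let $T_\gamma$ be the least number of edges in a path from $V_{\alpha N}$ to $\partial V_{\gamma N}$ along which the extended field is at most $\lambda$.

\begin{theorem}\label{thm-metric}
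For every $\gamma\in(\beta,1)$ we have $\E(T_\beta\mid T_\gamma<\infty)=O(N)$ as $N\to\infty$. Moreover,
$$\lim_{M\to\infty}\limsup_{N\to\infty}\P(T_\beta>MN\mid T_\beta<\infty)=0.$$
\end{theorem}

\subsection{Background and related work}

Ding and Li \cite{DL} proved versions of Theorems~\ref{thm-gff} and~\ref{thm-soup} with the length $Ne^{(\log N)^\chi}$, $\chi>1/2$, using Makarov's theorem. They asked whether a crossing of length $O(N)$ exists with positive probability \cite[Question 4]{DL}. Our results answer this for both models.

The best previous bound is $N(\log N)^{1/4}$. Ding and Wirth \cite{DW} showed that $T_\beta/(N(\log N)^{1/4})$ is tight given $T_\gamma<\infty$ for $\gamma>\beta$, and they raised the question of linearity again. Theorem~\ref{thm-metric} removes the logarithm and allows $\gamma=\beta$. Bi, Gao and Li \cite{BGL} state the lattice analogue of the Ding--Wirth bound and sketch a proof. We do not obtain a linear bound \emph{conditioned on connectivity} on the lattice; see Question~\ref{q1}.

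Related models can behave differently. Macroscopic paths in the two-sided level set $\{|\eta_N|\leq\lambda\}$ have length at least $N^{1+c}$ with high probability \cite{GZ}. For the trace of a single planar random walk, the simulations in \cite{ZDH} were fitted by $N(\log N)^{1/4}$.

\subsection{Discussion of the main proof ingredients}

We introduce a number $a(n)$ that measures how slowly a chemical ball can advance through a box of radius at most $n$, under the worst conditions outside the box. The aim is the inequality $a(n)\leq C+a(n)/2$.

\medskip\noindent{\bf Exploration.} As in \cite{DL,DW}, we grow a chemical ball and follow the conditional mean of an observable. This shows that a field of large mean $h$ very likely has crossings at scale $r$ of length $O(r\,a(r))$.

\medskip\noindent{\bf Steering.} Replace a segment by one of two broken lines that make an angle $\theta$ with it, choosing the side on which the field is higher. The relative loss in length is of order $\theta^2$, while the gain in height is of order $\sqrt\theta$. This trade-off is the one used by Ding and Goswami \cite{DG} for Liouville first passage percolation, and it appears earlier in the matching problem of Leighton and Shor \cite{LS}. We iterate it with $\theta=1/h$, where $h$ is the current local height, and use the previous crossings wherever the construction fails. The length improves to $O(r(1+a(r)h^{-2}))$.

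\medskip\noindent{\bf Renormalization.} Cut a box into many small boxes. The probabilities of escaping from these without touching the ball have a bounded sum of squares. This is a coarse-grained form of the quadratic variation bound in \cite{DW}. In most small boxes the field has a large positive or negative mean, so that a short open circuit or a barrier stops the ball from lingering. The Cauchy--Schwarz inequality then gives the desired recursion.

\subsection{Open problems}

\begin{question}\label{q1}
Does Theorem~\ref{thm-metric} hold for the lattice level sets and for the random walk loop soup? Our proof uses that the field equals $\lambda$ exactly on the boundary of a cluster.
\end{question}

\begin{question}
Does $N^{-1}D_{N,\lambda}(\partial V_{\alpha N},\partial V_{\beta N})$ converge in law on $[0,\infty]$?
\end{question}

\section{Percolation for Gaussian free fields}

In this section we prove Theorem~\ref{thm-gff}. We allow random thresholds on the edges so that the argument also covers the loop soup. For Theorems~\ref{thm-gff} and~\ref{thm-metric} all thresholds are zero.

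\subsection{Set-up and the exploration procedure}

Let $\GG\subset\mathbb R^2$ be the union of the closed edges of $\Z^2$. Brownian motion, harmonic functions and boundaries refer to $\GG$. We write $\Delta f$ for the sum of the outgoing slopes of $f$, $\cE(f)=\int_\GG(f')^2$, and $f(\nu)=\int f\,d\nu$. The symbol $|\cdot|$ is the Euclidean norm, $\dist$ is the $\ell_\infty$-distance, and $\|\cdot\|_p$ is the norm of $L^p(\P)$. A bound involving $C_p$ is asserted for every $1\le p<\infty$.

Let $Q(z,r)=\{w\in\GG:|w-z|_\infty<r\}$. A \emph{box} is a set $b=Q(z,r)$ with $z\in\Z^2$ and $r\in\mathbb N$, and then $kb=Q(z,kr)$. A \emph{rectangle} is the intersection of $\GG$ with an open axis-parallel rectangle with integer corners. For bounded open $U\subset\GG$, let $G_U$ be the inverse of $-\Delta$ with zero values off $U$. Let $\psi^U$ be the continuous centered Gaussian field with covariance $G_U$. If $U_N$ is the rectangle with vertex set $V_N\setminus\partial V_N$, we may take $\eta_N=-\psi^{U_N}$.

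We use the following standard facts; see \cite[Section 3]{Lupu} and \cite[Section 2]{DW} for the Markov properties and \cite[Chapters 4 and 6]{LL} for the random walk estimates.

\begin{itemize}
\item[(F1)] For a rectangle $U$, $G_U(w,w')\leq C\log\frac{2\diam U}{1+|w-w'|}$. If $U'\subset U$ is a union of disjoint rectangles, then $\psi^U=\psi^{U'}+\varphi^{U,U'}$ with independent summands. The field $\varphi=\varphi^{U,U'}$ is harmonic in $U'$. If $b=Q(z,r)$ and $4b\subset U'$, then
$$\|\varphi(z)\|_p\leq C_p\sqrt{\log(\diam U/r)},\qquad\big\|r\sup\nolimits_{3b}|\varphi'|\big\|_p\leq C_p.$$
(The second bound follows from the gradient estimate for harmonic functions, since $\varphi(w)-\varphi(z)$ has bounded variance for $w\in Q(z,7r/2)$.) If $U'=b$ and $U\supset Q(z,qr)$, then $\var\varphi(z)\geq c\log q-C$.

\item[(F2)] A \emph{stopping set} is a random compact set $K$ with finitely many components such that, for each open $O$, the event $\{K\subset O\}$ is determined by the field in $O$. Given the associated $\sigma$-field $\cF_K$, the field $\psi^U$ is a copy of $\psi^{U\setminus K}$ plus the harmonic extension of its values on $K\cup U^c$.

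\item[(F3)] (Beurling's estimate.) There is $\kappa\in(0,1)$ with the following property. Suppose that a closed set contains the vertices of a lattice path crossing $Q(w,r')\setminus Q(w,r)$, where $1\leq r\leq r'$. Then Brownian motion crosses this annulus, in either direction, before hitting the set with probability at most $C(r/r')^\kappa$.

\item[(F4)] For compact $K\subset U$, let $p_K$ be the probability of hitting $K$ before leaving $U$. The equilibrium measure $\eq_K$, defined by $p_K=G_U\eq_K$, has mass $\cp K=\cE(p_K)$. If $K\subset K'$, then $\eq_{K'}\leq\eq_K$ on $K$ and $\cp K'-\cp K=\cE(p_{K'}-p_K)$. Also, suppose that two lattice paths of diameter at least $r$ lie in a box of radius $Ar$. If $f=0$ at the vertices of one and $f\geq1$ at those of the other, then $\cE(f)\geq c(A)$.

\item[(F5)] (Cameron--Martin.) If $F$ vanishes off $U$, then $\P(\psi^U+F\in\cdot)\geq e^{-\cE(F)}\P(\psi^U\in\cdot)^2$. The two laws are within total variation distance $\sqrt{\cE(F)}$.
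\end{itemize}

The \emph{thresholds} $(\zeta_e)$ are i.i.d.\ nonnegative variables with all moments finite, indexed by the edges and independent of the fields. Constants may depend on their law. We apply (F2) conditionally on the thresholds and include them in $\cF_K$. Given a continuous function $\phi$ on $\GG$, an edge $e$ is \emph{open} if $\phi\geq\zeta_e$ on all of $e$.

\medskip\noindent{\bf Exploration procedure.} Let $S\subset\Z^2$ be finite. Put $\cA_0=S$, and let $\cA_t$ be the set of vertices at distance $t$ from $S$ in the graph of open edges. Let $\cI_t$ be the union of $S$ and, for all $x\in\cA_0\cup\dots\cup\cA_{t-1}$ and all edges $e\ni x$, the component of $x$ in $\{x\}\cup\{w\in e:\phi(w)\geq\zeta_e\}$.

The $\cI_t$ are increasing stopping sets, the vertex set of $\cI_t$ is $\cA_0\cup\dots\cup\cA_t$, and $\phi\geq0$ on $\cI_t\setminus S$. If Brownian motion started off $\cI_t$ can first hit $\cI_t$ at a point $w\notin\cA_t$, then the exploration of an edge stopped at $w$. Hence at such points
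\begin{equation}\label{eq-dead}
\phi(w)\leq\bar\zeta(w):=\max_{e\ni w}\zeta_e.
\end{equation}
An edge from $x\in\cA_t$ to a vertex outside $\cI_t$ is unexplored. So, for $x\in\cA_t\cap U$ and a vertex $w\in U\setminus\cI_t$,
\begin{equation}\label{eq-last}
\P_w(\text{Brownian motion leaves }U\setminus\cI_t\text{ at }x)=\sum_{y\sim x}G_{U\setminus\cI_t}(w,y).
\end{equation}

For a box $b=Q(z,r)$ with $4b\cap S=\emptyset$, let $g^b_t(y)$ be the probability that Brownian motion from $y$ leaves $2b$ strictly before hitting $\cI_t$. Define
$$W_t(b)=\sum_{x\in\cA_t\cap b}\phi(x)\sum_{y\sim x}g^b_t(y),\qquad\cW(b)=\sum_{t\geq1}W_t(b),\qquad[f]_b=1+\sup_{3b}|f|+r\sup_{3b}|f'|.$$
An \emph{environment} for $b$ consists of a finite source $S$ disjoint from $4b$, a continuous function $f$ on $\GG$ that is Lipschitz on $3b$, and fixed values for the thresholds of the edges not meeting $4b$. In an environment we take $\phi=f+\psi^{4b}$, and the other thresholds remain random. For real $n\geq1$, let $a(n)$ be the least number $a\geq1$ such that
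\begin{equation}\label{eq-a}
\E\,\cW(b)\leq a\,r\,[f]_b
\end{equation}
for all boxes of radius $r\leq n$ and all environments. The function $a$ is nondecreasing. Since $\cW(b)\leq4\sum_{x\in b\cap\Z^2}|\phi(x)|$, we have $a(n)\leq Cn^2$.

\begin{prop}\label{prop-key}
$\sup_na(n)<\infty$.
\end{prop}

The proof occupies the next four subsections. If $\phi=f+\psi^U$ and $U'\subset U$, the \emph{data outside $U'$} are $\varphi^{U,U'}$ and the thresholds of the edges not meeting $U'$. Conditioning on the data outside $4b$ produces an environment for $b$, with function $f+\varphi^{U,4b}$.

\subsection{A lower bound on the conditional mean}

Let $b=Q(z,r)$, let $U$ be a rectangle with $4b\subset U\subset Ab$, and write $\psi=\psi^U$. Constants in this subsection may depend on $A$. Put
$$Y=\frac1r\sup_{3b}|\psi|+\max_{s,w}\ \frac sr\sup_{Q(w,3s)}|\varphi^{U,Q(w,4s)}|,$$
where $s\in\{1,2,4,\dots\}$, $w\in s\Z^2$ and $Q(w,4s)\subset3b$. There are $O((r/s)^2)$ choices of $w$ for each $s$. Summing $p$-th moments with $p>2$ and using (F1) gives $\|Y\|_p\leq C_p$. The next argument is in the spirit of Domar's work \cite{Domar} on subharmonic minorants.

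\begin{lemma}\label{lem-mean}
Let $\theta\in\mathbb R$. Let $K$ be a stopping set such that $\psi\geq\theta$ on $K\cap3b$ and every point of $K\cap3b$ is joined within $K$ to $\partial(3b)$. Put $u=\E(\psi\mid\cF_K)$ and $\bar Y=\E(Y\mid\cF_K)$. Then $(\theta-u)^+\leq C(\bar Y+|\theta|)$ on $\overline{2b}$.
\end{lemma}

\begin{proof}
For $v\in3b$ let $\delta(v)=3r-|v-z|_\infty$ and $d(v)=\dist(v,K)\wedge\delta(v)$. We first claim that
\begin{equation}\label{eq-crude}
|u(v)|\leq10r\bar Y/(1\vee d(v)).
\end{equation}
If $d(v)<5$, use the first term of $Y$. Otherwise take a dyadic $s\in(d(v)/10,d(v)/5]$ and $w\in s\Z^2$ within distance $s$ of $v$. The box $Q(w,4s)$ lies in $3b\setminus K$, so $u$ is harmonic there and equals $\E(\varphi^{U,Q(w,4s)}\mid\cF_K)$. This gives \eqref{eq-crude}.

The function $m=(\theta-u)^+$ vanishes on $K\cap3b$ and is subharmonic on $3b\setminus K$. Let $v$ maximize $\delta m$ over $\overline{3b}$; we may assume that the maximum is positive. Then $m\leq2m(v)$ on $Q(v,\delta(v)/2)$. Optional stopping and (F3) give
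$$m(v)\leq C\Big(\frac{1\vee d(v)}{\delta(v)}\Big)^\kappa m(v),$$
so $1\vee d(v)\geq c\delta(v)$. By \eqref{eq-crude}, $\delta(v)m(v)\leq Cr(\bar Y+|\theta|)$. The lemma follows because $\delta\geq r$ on $\overline{2b}$.
\end{proof}

\begin{lemma}\label{lem-barrier}
For $\theta>0$, the probability that $\{\psi\geq\theta\}$ contains a path from $\overline b$ to $\partial(3b)$ is at most $C_p\theta^{-p}$.
\end{lemma}

\begin{proof}
Let $K$ be the union of $\partial(3b)$ and the components of $\{\psi\geq\theta\}\cap\overline{3b}$ that meet it. It suffices to show that $\theta\leq C\bar Y$ whenever there is a point $v\in K\cap\overline b$. Let $c_1$ be a small constant. If $c_1r<5$, then $\theta\leq u(v)\leq r\bar Y\leq C\bar Y$. Otherwise Lemma~\ref{lem-mean} and (F3) give $(\theta-u)^+\leq(\bar Y+\theta)/2$ on $Q(v,c_1r)$. This set contains a box $Q(w,4s)$ from the definition of $Y$ with $s>c_1r/10$. Averaging $u$ over its boundary gives
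$$(\theta-\bar Y)/2\leq\E(\varphi^{U,Q(w,4s)}\mid\cF_K)(w)\leq10\bar Y/c_1.\qedhere$$
\end{proof}

\begin{lemma}\label{lem-one-time}
In every environment for $b$ and for every $t$, we have $\E W_t(b)\leq C[f]_b$.
\end{lemma}

\begin{proof}
Let $u=\E(\psi^{4b}\mid\cF_{\cI_t})$. Apply Lemma~\ref{lem-mean} with $K=\cI_t$ and $\theta=-[f]_b$. It gives a random $m\geq[f]_b$ with $\E m\leq C[f]_b$ and $u+m\geq0$ on $\overline{2b}$. Note that $u+m\geq\phi$ on $\cI_t\cap2b$.

Let $g=\sum_{w\in2b\cap\Z^2}G_{2b\setminus\cI_t}(w,\cdot)$. Let $\chi(w)=r^{-2}\sum_{i=1}^2((|w_i-z_i|-r)^+)^2$ at vertices, extended linearly to edges. Then $\chi\geq0$, $\chi\geq1$ on $\partial(2b)$, and $\Delta\chi\leq4r^{-2}$. Thus $\chi+4r^{-2}g$ is superharmonic on $2b\setminus\cI_t$ and dominates $g^b_t$. As $\chi=0$ on $\overline b$, we have $g^b_t\leq4r^{-2}g$ there. By \eqref{eq-last} and optional stopping for $u+m$,
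$$W_t(b)\leq4r^{-2}\sum_{w\in2b\cap\Z^2}(u(w)+m).$$
Now take expectations and use $\E u=0$.
\end{proof}

\subsection{Crossings of length $O(r\,a(r))$}

We first pass from \eqref{eq-a} to a region that contains the source.

\begin{lemma}\label{lem-whitney}
Let $A,h,s\geq1$, and let $U$ be a rectangle of diameter at most $As$. Let $S\subset U$ be the vertex set of a horizontal segment or a closed square, of diameter at least $s/A$. Let $\Lambda\subset\Z^2$ satisfy $\dist(\Lambda,U^c)\geq s/A$. Let $\phi=f+\psi^U$ with $f$ deterministic and $|f|+s|f'|\leq Ah$. Suppose that the random functions $0\leq g_t\leq A$ vanish on $\cI_t$ and are harmonic off $\cI_t$ within distance $s/A$ of $\Lambda$. Then
$$\E\sum_{t\geq1}\ \sum_{x\in\cA_t\cap\Lambda}\phi(x)\sum_{y\sim x}g_t(y)\leq C(A)\,h\,s\,a(s).$$
\end{lemma}

\begin{proof}
Consider the vertices of $\Lambda$ whose distance from $S$ lies in $[2^j,2^{j+1})$, where $1\leq2^j\leq As$. Put $r=\lfloor2^j/(10A^2)\rfloor$. If $r\geq1$, cover them by $O(s2^{-j})$ boxes $b$ of radius $r$ centered at such vertices. Then $4b\subset U\setminus S$. By (F3) applied to $S$, we have $g_t\leq C(2^j/s)^\kappa$ on $\overline{2b}$, and hence $g_t\leq C(2^j/s)^\kappa g_t^b$ there. By \eqref{eq-a} and (F1),
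$$\E\,\cW(b)\leq Cr\,a(s)\,h\log(2As2^{-j}).$$
So these vertices contribute at most $Chs\,a(s)(2^j/s)^\kappa\log(2As2^{-j})$. If $r=0$, the same bound holds: there are $O(s)$ vertices, and each contributes at most $Cs^{-\kappa}\E|\phi(x)|$. Sum over $j$.
\end{proof}

From now on, an event $\cG$ attached to a rectangle $U$ depends only on $\psi^U$ and the thresholds of the edges meeting $U$.

\begin{lemma}\label{lem-cross}
Let $s\geq100$ be an integer, let $h\geq1$, and put
$$R=\GG\cap\big((-40s,40s)\times(-4s,4s)\big),\qquad R'=\GG\cap\big([-30s,30s]\times[-3s,3s]\big).$$
Let $T$ be the least length of a path in $R'$ that joins its short sides and is open for $h+\psi^R$. There is an event $\cG$ with $\P(\cG^c)\leq C_ph^{-p}$ and $\E(T;\cG)\leq Cs\,a(s)$.
\end{lemma}

\begin{proof}
Let $J=[-32s,36s]\times\{0\}$ and let $S$ be the vertex set of $[-32s,-30s]\times\{0\}$. Let $\nu$ be the uniform law on the vertices of $Q((35s,0),s/4)$. Brownian motion started from $\nu$ hits $S$ before reaching distance $s/2$ from $J$ with probability at least some constant $c_0>0$.

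Let $f=h$ within distance $s/2$ of $J$, let $f=-c_0h/2$ at distance at least $s$ from $J$, and let $f$ be affine in $\dist(\cdot,J)$ in between. Explore $\phi=f+\psi^R\leq h+\psi^R$ from $S$. Put
$$\Lambda=\{x\in\Z^2:\dist(x,J)<3s,\ x_1<30s\},\qquad\tau=\inf\{t:\cA_t\not\subset\Lambda\}.$$
For $t<\tau$, let $\omega_t$ be the exit distribution from $R\setminus\cI_t$ of Brownian motion started from $\nu$, and let $W_t=\sum_{x\in\cA_t}\omega_t(x)\phi(x)$. By (F1), $G_R\nu\leq C$. Apply \eqref{eq-last} and Lemma~\ref{lem-whitney} with $g_t=\1_{t<\tau}G_{R\setminus\cI_t}\nu$ to get
\begin{equation}\label{eq-sumW}
\E\sum_{1\leq t<\tau}W_t\leq Chs\,a(s).
\end{equation}

Consider the martingale $M_t=\E(\psi^R(\nu)\mid\cF_{\cI_t})$. For $t<\tau$, the measure $\omega_t$ gives mass at least $c_0$ to $\cI_t\cap\{f=h\}$. Hence \eqref{eq-dead} yields
$$M_t=\sum_{w\in\cI_t}\omega_t(w)(\phi(w)-f(w))\leq W_t+\bar\zeta(\omega_t)-c_0h/2.$$
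By Doob's inequality, $\|\sup_t|M_t|\|_p\leq C_p$. We also have
\begin{equation}\label{eq-noise}
\big\|\sup\nolimits_{t<\tau}\bar\zeta(\omega_t)\big\|_p\leq C_p.
\end{equation}
This is trivial for zero thresholds, and is proved in general, independently of the rest of this section, in Lemma~\ref{lem-noise}. Therefore, outside an event of probability $C_ph^{-p}$,
\begin{equation}\label{eq-Wlow}
W_t\geq c_0h/4\qquad\text{for all }1\leq t<\tau.
\end{equation}

Cover the vertices at distance $2s$ from $J$ by $O(1)$ boxes $b$ of radius $\lfloor s/4\rfloor$ centered at such vertices. An open path from $S$ to distance $3s$ from $J$ crosses some $3b\setminus b$, and $\psi^R\geq c_0h/2$ along that crossing. By Lemma~\ref{lem-barrier}, such a path exists with probability at most $C_ph^{-p}$.

Let $\cG$ be the event that there is no such path and \eqref{eq-Wlow} holds. On $\cG$ we have $\tau<\infty$, since otherwise $\cA_t$ would eventually be empty. An open path of length $\tau$ then leaves $\Lambda$ through the line $x_1=30s$. Thus
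$$T\leq\tau\leq1+\frac4{c_0h}\sum_{1\leq t<\tau}W_t\quad\text{on }\cG,$$
and \eqref{eq-sumW} finishes the proof.
\end{proof}

We need objects that can be concatenated at no cost. Let $x\neq y$ be vertices and $\rho=|x-y|$. A \emph{link} from $x$ to $y$ is a connected union of open edges within Euclidean distance $3\rho$ of $x$ that contains, for each $w\in\{x,y\}$, either $w$ itself or a circuit around $w$ within Euclidean distance $\rho/4$ of $w$. Its \emph{length} is its number of edges.

A link from $x$ to $y$ meets every link from $y$ to $y'$, provided that $1/2\leq|y-y'|/|x-y|\leq2$. Indeed, if their (possibly degenerate) circuits at $y$ are disjoint, then they are nested, and the link containing the inner one must cross the outer one.

Call $(x,y,h,U)$ \emph{admissible} if $U$ is a rectangle and $Q(x,10\rho)\subset U\subset Q(x,h^{10}\rho)$. In that case let $L$ be the least length of a link from $x$ to $y$ for the field $h+\psi^U$.

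\begin{lemma}\label{lem-link}
If $(x,y,h,U)$ is admissible, $h\geq2$ and $\rho\geq10^5$, then there is an event $\cG_0$ with $\P(\cG_0^c)\leq C_ph^{-p}$ and $\E(L^2;\cG_0)\leq(C\rho\,a(\rho))^2$.
\end{lemma}

\begin{proof}
Let $s=\lfloor\rho/1000\rfloor$. Take a horizontal edge of the coarse grid $40s\Z^2$ inside $Q(x,3\rho/2)$. Let $R_\pm$ and $R'_\pm$ be the translates of $R$ and $R'$ centered at its midpoint $\pm(0,4s)$. Write $\psi^U=\psi^{R_+}+\psi^{R_-}+\varphi$. By (F1), the supremum of $|\varphi|$ on $R'_+\cup R'_-$ has $L^p$ norm at most $C_p\sqrt{\log h}$. Hence it is at most $h/2$ outside an event of probability $C_ph^{-p}$.

Apply Lemma~\ref{lem-cross} to $h/2+\psi^{R_\pm}$. The resulting pairs $(T_\pm,\cG_\pm)$ are independent, so
$$\E\big((T_+\wedge T_-)^2;\cG_+\cap\cG_-\big)\leq\E(T_+;\cG_+)\,\E(T_-;\cG_-)\leq(Cs\,a(s))^2.$$
Do this for all $O(1)$ horizontal and vertical coarse edges in $Q(x,3\rho/2)$, and let $\cG_0$ be the intersection of all the good events. Each selected crossing stays within $7s$ of the line through its coarse edge and extends $10s$ beyond both endpoints. So the crossings of perpendicular adjacent coarse edges intersect. Their union is a connected net that has circuits around $x$ and $y$ within Euclidean distance $100s$. It is therefore a link.
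\end{proof}

\subsection{Steering towards high values}

Fix a norm $\nn\geq|\cdot|_1$ on $\mathbb R^2$ that is $C^2$ away from the origin. Constants in this subsection may depend on $\nn$.

\begin{prop}\label{prop-steer}
There are constants $h_0,C_0\geq1$ with the following property. Let $n\geq1$ and
$$\ell(h)=1+h^{-1/4}+C_0\,a(n)\,h^{-2}.$$
If $(x,y,h,U)$ is admissible, $h\geq h_0$ and $\rho=|x-y|\leq n$, then there is an event $\cG$ with
$$\P(\cG^c)\leq h^{-30},\qquad\E(L;\cG)\leq\nn(y-x)\,\ell(h).$$
\end{prop}

\begin{proof}
We use induction on the integer $\rho^2$. The constants $c,C,C_p$ below do not depend on $h_0$, $C_0$ or $n$. We take $h_0$ large, and then $C_0$ large.

\medskip\noindent{\bf Step 1: short distances and low heights.} If $\rho\leq h^{20}$, let $\cG$ be the event that a fixed shortest lattice path from $x$ to $y$ is open. The path has at most $2h^{20}$ edges and the field has variance $O(\log h)$. A union bound gives $\P(\cG^c)\leq h^{-30}$, and $L\leq|y-x|_1$ on $\cG$.

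If $\rho>h^{20}$ and $h\leq2h_0$, take $\cG=\cG_0$ from Lemma~\ref{lem-link}. This suffices once $C_0\geq Ch_0^2$. From now on assume $\rho>h^{20}$ and $h>2h_0$.

\medskip\noindent{\bf Step 2: two broken lines.} Let $v=y-x$, let $v^\perp$ be its rotation by $\pi/2$, and let $k=2\lceil h^7\rceil$. For $\sigma=\pm1$ and $0\leq i\leq k$, let $x_i^\sigma$ be a vertex nearest to
$$x+\frac ik\,v+\sigma\,\frac{i\wedge(k-i)}{kh}\,v^\perp.$$
For $i<k$ put $v_i^\sigma=x^\sigma_{i+1}-x^\sigma_i$. Then $v_i^\sigma=(v\pm v^\perp/h)/k+O(1)$, with each sign occurring $k/2$ times. The first-order terms in the expansion of $\nn$ cancel in the sum, and $k/\rho\leq h^{-12}$. Thus
\begin{equation}\label{eq-length}
\nn(v_i^\sigma)=\frac{\nn(v)}k\big(1+O(h^{-1})\big),\qquad\sum_{i<k}\nn(v_i^\sigma)\leq\nn(v)(1+Ch^{-2}).
\end{equation}

Let $U_i^\sigma=Q(x_i^\sigma,\lceil\rho h^{-2}\rceil)$ and $\varphi_i^\sigma=\varphi^{U,U_i^\sigma}$. Let $\delta_i^\sigma$ be the minimum of $\varphi_i^\sigma$ within Euclidean distance $3|v_i^\sigma|$ of $x_i^\sigma$, rounded down to a multiple of $h^{-5}$. The radius of $U_i^\sigma$ is of order $h^5|v_i^\sigma|$, so (F1) gives
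\begin{equation}\label{eq-delta}
\|\delta_i^\sigma\|_p\leq C_p\sqrt{\log h},\qquad\|\delta_i^\sigma-\varphi_i^\sigma(x_i^\sigma)\|_2\leq Ch^{-5}.
\end{equation}

\medskip\noindent{\bf Step 3: choose a side.} Consider the thin region $\{x+t_1v+t_2v^\perp:|t_1|\leq2,\ |t_2|\leq1/h\}$. Let $0\leq\chi\leq1$ equal $1$ on it, vanish outside its dilation by a factor $2$ about $x$, and have Lipschitz constant $O(h/\rho)$. Define
$$F(w)=\chi(w)\,h\,\langle w-x,v^\perp\rangle/\rho^2$$
at vertices and extend linearly to edges. Then $F$ is supported in $U$, on $O(\rho^2/h)$ edges, and has slope $O(h/\rho)$. Hence $\cE(F)\leq Ch$. The variable
$$Z=\cE(F)^{-1/2}\sum_{w\in\Z^2}\psi^U(w)\,(-\Delta F)(w)$$
is standard normal, and its covariance with $\psi^U(w)$ is $F(w)/\sqrt{\cE(F)}$.

Each $\overline{U_i^\sigma}$ lies in the thin region, where $F$ is affine. So $\Delta F=0$ in $U_i^\sigma$, and $Z$ is a function of $\varphi_i^\sigma$. It follows that
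$$\E\big(\varphi_i^\sigma(x_i^\sigma);\sigma Z>0\big)=\frac{\sigma F(x_i^\sigma)}{\sqrt{2\pi\cE(F)}},\qquad\sigma F(x_i^\sigma)=\frac{i\wedge(k-i)}k+O(h/\rho).$$
Together with \eqref{eq-delta}, this gives the gain in height:
\begin{equation}\label{eq-gain}
\frac1k\sum_{i,\sigma}\E(\delta_i^\sigma;\sigma Z>0)\geq ch^{-1/2}.
\end{equation}

\medskip\noindent{\bf Step 4: apply the induction hypothesis.} Let $\cG$ be the event that $\cG_0$ from Lemma~\ref{lem-link} occurs and $|\delta_i^\sigma|\leq h/2$ for all $i,\sigma$. By \eqref{eq-delta}, $\P(\cG^c)\leq h^{-30}$.

Fix $(i,\sigma)$ and condition on $\varphi_i^\sigma$. If $|\delta_i^\sigma|\leq h/2$, then $h+\delta_i^\sigma$ takes one of finitely many values, all at least $h_0$, and $(x_i^\sigma,x_{i+1}^\sigma,h+\delta_i^\sigma,U_i^\sigma)$ is admissible. The induction hypothesis supplies an event $\cG_i^\sigma$ and a link for $h+\delta_i^\sigma+\psi^{U_i^\sigma}$. By the definition of $\delta_i^\sigma$, this link is also open for $h+\psi^U$. We use no independence between different pairs $(i,\sigma)$.

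Let $\mathcal B$ be the event that for some $(i,\sigma)$ we have $|\delta_i^\sigma|\leq h/2$ but $\cG_i^\sigma$ fails. Then $\P(\mathcal B)\leq2k(h/2)^{-30}$. By Lemma~\ref{lem-link} and Cauchy--Schwarz,
\begin{equation}\label{eq-fail}
\E(L;\cG\cap\mathcal B)\leq C\rho\,a(n)\,h^{-11}.
\end{equation}
On $\cG\setminus\mathcal B$, the links along the side with $\sigma Z>0$ join up to a link from $x$ to $y$. Since $Z$ is a function of each $\varphi_i^\sigma$,
\begin{equation}\label{eq-success}
\E(L;\cG\setminus\mathcal B)\leq\sum_{i,\sigma}\nn(v_i^\sigma)\,\E\big(\ell(h+\delta_i^\sigma);\ \sigma Z>0,\ |\delta_i^\sigma|\leq h/2\big).
\end{equation}

Put $\mu=-\ell'(h)$. For large $C$, the polynomial $\ell(h)-\mu\delta+C\mu\delta^2/h$ dominates $\ell(h+\delta)$ when $|\delta|\leq h/2$, and is nonnegative for all $\delta$. Combining this with \eqref{eq-length}--\eqref{eq-success}, we obtain
$$\frac{\E(L;\cG)}{\nn(v)}\leq\ell(h)-c\mu h^{-1/2}+C\mu\,\frac{\log h}h+C\ell(h)h^{-2}+Ca(n)h^{-11}.$$
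Finally, $\mu=\frac14h^{-5/4}+2C_0a(n)h^{-3}$, so $\ell(h)\leq8\mu h^{5/4}$ and $a(n)\leq\mu h^3$. The last three terms therefore sum to $O(\mu h^{-3/4})$. For large $h_0$ this is less than $c\mu h^{-1/2}$, which closes the induction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-key}}

Let $\cW^*(b)$ be the sum of $W_t(b)$ over those $t$ for which $\cI_t$ does not separate $4b$ from $\partial(40b)$ in $\GG$. The next lemma improves on \eqref{eq-a} when the mean is large and nearly constant.

\begin{lemma}\label{lem-high}
Let $b=Q(z,r)$, $S\cap40b=\emptyset$ and $\phi=f+\psi^{40b}$, where $f$ is continuous, and Lipschitz on $30b$. Fix the thresholds of the edges not meeting $40b$. Put $m=|f(z)|$ and $\xi=r\sup_{30b}|f'|$. Then
$$\E\,\cW^*(b)\leq Cr(1+m)+Cr\,a(r)\Big(\frac1{1+m}+\xi\1_{m\leq200\xi}\Big).$$
\end{lemma}

\begin{proof}
Let $\mathcal O$ be the $\sigma$-field of the data outside $4b$. Put $\varphi=\varphi^{40b,4b}$ and $f^*=f+\varphi$. By (F1), $\|[\varphi]_b\|_p\leq C_p$, and by \eqref{eq-a},
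\begin{equation}\label{eq-plain}
\E(\cW(b)\mid\mathcal O)\leq r\,a(r)\,[f^*]_b.
\end{equation}
Hence $\E\,\cW(b)\leq Cr\,a(r)(1+m+\xi)$. This proves the lemma if $m\leq200\xi$ or $m\leq2h_0$, where $h_0$ comes from Proposition~\ref{prop-steer} with $\nn=\sqrt2\,|\cdot|$. In the remaining case put $h=m/2$. Then $[f]_b\leq Ch$, and either $f\leq-h$ on $30b$ or $f\geq h$ on $30b$.

Suppose $f\leq-h$. Then $\cW(b)=0$ unless $\{\psi^{40b}\geq h\}$ crosses $15b\setminus5b$. This event belongs to $\mathcal O$ and has probability $O(h^{-4})$ by Lemma~\ref{lem-barrier}. By \eqref{eq-plain} and Cauchy--Schwarz, $\E\,\cW(b)\leq Cr\,a(r)/h$.

Suppose $f\geq h$. Let $\Gamma$ be a shortest open circuit around $z$ in $30b\setminus5b$, with ties broken by a fixed rule. Let $|\Gamma|$ be its length, which is infinite if there is none. The circuit $\Gamma$ is $\mathcal O$-measurable. So is the first time $t_0$ at which $\cA_t$ meets it, because the exploration cannot enter $4b$ earlier. We have $W_t(b)=0$ for $t\leq t_0$, and $\cI_t$ contains all vertices of $\Gamma$ for $t\geq t_0+|\Gamma|$. By Lemma~\ref{lem-one-time} and \eqref{eq-plain},
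\begin{equation}\label{eq-min}
\E(\cW^*(b)\mid\mathcal O)\leq[f^*]_b\,\min\{C|\Gamma|,\ r\,a(r)\}.
\end{equation}
Apply Proposition~\ref{prop-steer}, with $n=r$ and $U=40b$, to the $80$ pairs of consecutive points of $z+r\Z^2$ on the square $|w-z|_\infty=10r$. The union of the links contains a circuit around $z$ in $30b\setminus5b$. Intersect the $80$ good events with $\{[\varphi]_b\leq h\}$. This gives an event $\cG$ on which $[f^*]_b\leq Ch$, with
$$\P(\cG^c)\leq Ch^{-4},\qquad\E(|\Gamma|;\cG)\leq Cr(1+a(r)h^{-2}).$$
In \eqref{eq-min}, use the first term of the minimum on $\cG$ and the second on $\cG^c$. We get $\E\,\cW^*(b)\leq Cr(h+a(r)/h)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-key}]
Let $q\geq1000$ be an integer to be chosen; the constants $c,C$ do not depend on it. Take a box $B=Q(0,r_B)$ with $q\leq r_B\leq n$ and an environment for $B$, so that $\phi=f+\psi^{4B}$. Let $r=\lfloor r_B/q\rfloor$. The $O(q^2)$ boxes $b=Q(z,r)$ with $z\in r\Z^2\cap B$ cover the vertices of $B$.

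\medskip\noindent{\bf Step 1: decompose into small boxes.} Let $\tau_b$ be the first time at which $\cA_t$ meets $\partial(40b)$. Put $\ee_b=\max_{\overline{2b}}g^B_{\tau_b}$, with $\ee_b=0$ if $\tau_b=\infty$. This variable is determined by the data outside $40b$.

If $\cA_t$ meets $b$, then $t>\tau_b$, and the maximum principle gives $g_t^B\leq\ee_bg_t^b$ on $2b$. Moreover, $g_t^B=0$ on $4b$ once $\cI_t$ separates $4b$ from $\partial(40b)$. Thus $\cW(B)\leq\sum_b\ee_b\cW^*(b)$. Let $\Theta_b$ be the conditional expectation of $\cW^*(b)$ given the data outside $40b$. Then
\begin{equation}\label{eq-CS}
\E\,\cW(B)\leq\E\sum_b\ee_b\Theta_b\leq\Big(\E\sum_b\ee_b^2\Big)^{1/2}\Big(\sum_b\|\Theta_b\|_2^2\Big)^{1/2}.
\end{equation}

\medskip\noindent{\bf Step 2: control the escape probabilities.} We claim that $\sum_b\ee_b^2\leq C$ for every realization. Split the boxes into $O(1)$ classes, in each of which the boxes $200b$ are disjoint. In one class, list the boxes with $\tau_b<\infty$ as $b_1,b_2,\dots$ in nondecreasing order of $\tau_b$.

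Let $P_i$ be the vertex set of a lattice path in $\cI_{\tau_{b_i}}\cap\overline{50b_i}$ from $\partial(50b_i)$ to $\partial(40b_i)$. Let $K_i$ consist of $P_1,\dots,P_{i-1}$ and the vertices of $\cI_{\tau_{b_i}}$ in $Q(0,3r_B/2)\setminus\bigcup_j100b_j$. Put $K_i'=K_i\cup P_i$. Then
$$K_1\subset K_1'\subset K_2\subset K_2'\subset\dots\subset Q(0,3r_B/2).$$
We use (F4) in the domain $2B$. The function $1-p_{K_i}$ is nonnegative and harmonic in $100b_i$. It dominates $g^B_{\tau_{b_i}}$, since $K_i\subset\cI_{\tau_{b_i}}$. By Harnack's inequality, $p_{K_i'}-p_{K_i}\geq c\,\ee_{b_i}$ on $P_i$. This difference vanishes on $K_i$, which contains the vertices of a path crossing $200b_i\setminus100b_i$. Therefore
$$\cp K_i'-\cp K_i=\cE(p_{K_i'}-p_{K_i})\geq c\,\ee_{b_i}^2.$$
The left sides sum to at most $\cp\overline{Q(0,3r_B/2)}\leq C$, which proves the claim.

\medskip\noindent{\bf Step 3: most small boxes have a large mean.} Apply Lemma~\ref{lem-high} with the function $f+\varphi^{4B,40b}$. By (F1), its parameter $m$ is the absolute value of a Gaussian variable with mean $f(z)$ and variance between $c\log q-C$ and $C\log q$. Also $\xi\leq[f]_B/q+\xi_0$, where $\|\xi_0\|_4\leq C$. Considering which of these two summands is larger, we find
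$$\xi\1_{m\leq200\xi}\leq2[f]_B/q+2\xi_0\1_{m\leq400\xi_0}.$$
As $q\to\infty$, the variable $m$ tends to infinity in probability, uniformly in $B$, $b$ and $f$. Hence $\|(1+m)^{-1}\|_2$ and $\|\xi_0\1_{m\leq400\xi_0}\|_2$ tend to zero uniformly. So there are numbers $\epsilon_q\to0$ such that
$$\|\Theta_b\|_2\leq Cr\,[f]_B\big(\sqrt{\log q}+\epsilon_q\,a(n)\big).$$
Insert this and Step 2 into \eqref{eq-CS}, and use $qr\leq r_B$. Boxes of radius less than $q$ are covered by $a(q)\leq Cq^2$. We conclude that
$$a(n)\leq Cq^2+C\epsilon_q\,a(n).$$
Choose $q$ with $C\epsilon_q\leq1/2$. Since $a(n)$ is finite, $a(n)\leq2Cq^2$ for all $n$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-gff}}

Let $T$ be the least length of a path between $\partial V_{\alpha N}$ and $\partial V_{\beta N}$ that is open for $\lambda+\psi^{U_N}$. Constants may now depend on $\alpha$, $\beta$ and $\epsilon$.

\begin{prop}\label{prop-final}
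For every $\epsilon\in(0,1)$ there are $\lambda_1,c>0$ such that:
\begin{enumerate}
\item[(a)] $\P(T>(1+\epsilon)d_N)\leq2e^{-c\lambda^2}$ for $\lambda\geq\lambda_1$ and $N\geq\lambda^3$;
\item[(b)] $\P(T\leq(1+\epsilon)d_N)\geq ce^{-\lambda^2/c}$ for $\lambda\in\mathbb R$ and $N\geq\lambda_1^3$.
\end{enumerate}
\end{prop}

\begin{proof}
For (a) we make about $\lambda^2$ independent attempts. Let $m=\lfloor\lambda^2\rfloor$ and $r=\lfloor\alpha N/(200m)\rfloor$. Consider the disjoint strips
$$R_j=\{w\in U_N:|w_2-40rj|<20r\},\qquad1\leq j\leq m.$$
On the midline of $R_j$ take a chain of vertices with spacing $r$ and total length at most $d_N+5r$. Let it start at least $r$ inside $V_{\alpha N}$ and end at least $r$ outside $V_{\beta N}$. It has $O(\lambda^2)$ vertices.

Choose $\nn(v)=\sum_{i=1}^2(v_i^2+\epsilon^2|v|^2/64)^{1/2}$, so that $\nn((1,0))\leq1+\epsilon/4$. For large $\lambda$, consecutive vertices of the chain are admissible with $h=\lambda/2$ and $U=R_j$. By Proposition~\ref{prop-key}, $\ell(h)\to1$ as $h\to\infty$, uniformly in $n$. Proposition~\ref{prop-steer} therefore gives an event $\cG_j$, with $\P(\cG_j^c)=O(\lambda^{-28})$, such that the total length $L_j$ of the links along the chain satisfies $\E(L_j;\cG_j)\leq(1+\epsilon/2)d_N$. Here the links are open for $\lambda/2+\psi^{R_j}$. By Markov's inequality, $\P(L_j\leq(1+\epsilon)d_N)\geq c$.

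The $L_j$ are independent of each other and of $\varphi=\psi^{U_N}-\sum_j\psi^{R_j}$. Let $\Xi_j$ be the supremum of $|\varphi|$ within distance $3r$ of the $j$-th chain. By (F1) with $p=4$, $\E\,\Xi_j\leq C\sqrt{\lambda\log\lambda}$. The average $m^{-1}\sum_j\Xi_j$ is a supremum of Gaussian variables $m^{-1}\sum_j\pm\varphi(w_j)$. For $i\neq j$, the covariance of $\varphi(w_i)$ and $\varphi(w_j)$ is $G_{U_N}(w_i,w_j)$. By (F1), these variables have variance at most
$$\frac C{m^2}\sum_{i,j}\log\frac{Cm}{1+|i-j|}\leq C.$$
The Borell--TIS inequality shows that $m^{-1}\sum_j\Xi_j\leq\lambda/4$ with probability at least $1-e^{-c\lambda^2}$. On this event at least $m/2$ strips have $\Xi_j\leq\lambda/2$, and in these strips the links are open for $\lambda+\psi^{U_N}$. The conditional probability that all of them have $L_j>(1+\epsilon)d_N$ is at most $(1-c)^{m/2}$. This proves (a).

For (b), enlarge $\lambda_1$ so that the bound in (a) is at most $1/2$ at $\lambda=\lambda_1$. The variable $T$ depends on the field only in the square spanned by $V_{\beta N}$. Apply (F5) with a function that equals $\lambda-\lambda_1$ on this square and has energy $O((\lambda-\lambda_1)^2)$.
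\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-gff}]
Take all thresholds to be zero. An open path then lies in $\{\eta_N\leq\lambda\}$, so $D_{N,\lambda}(\partial V_{\alpha N},\partial V_{\beta N})\leq T$. Part (b) gives \eqref{eq-main2} except for finitely many $N$. For those it suffices to require $\eta_N\leq\lambda$ on one fixed shortest path.

The bound \eqref{eq-main1} is trivial for bounded $\lambda$. By part (a), it remains to treat large $\lambda$ and $N<\lambda^3$. Let $m=\lfloor\alpha N/4\rfloor$. For $1\leq j\leq m$, let $\Xi_j$ be the maximum of $|\eta_N|$ over the row at height $j$. Then $\E\,\Xi_j\leq C\log N=o(\lambda)$, and the variance bound above still applies. So with probability at least $1-e^{-c\lambda^2}$, some row has $\Xi_j\leq\lambda$. That row contains a crossing of length $d_N$.
\end{proof}

\section{Percolation on the metric graph}

In this section all thresholds are zero. We explore $\phi=\lambda+\psi^{U_N}$ from $S=V_{\alpha N}$, so that $T_\gamma$ is the first time at which $\cA_t$ meets $\partial V_{\gamma N}$. We write $\cI_\infty=\bigcup_t\cI_t$. Constants may depend on $\alpha$, $\beta$ and $\lambda$, and $N$ is large.

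\begin{proof}[Proof of Theorem~\ref{thm-metric}]
By Proposition~\ref{prop-final}(b), $\P(T_\gamma<\infty)$ is bounded away from zero for each $\gamma\in[\beta,1)$. It therefore suffices to prove
\begin{gather}
\E(T_\beta;T_\gamma<\infty)\leq C(\gamma)N\quad\text{for }\gamma>\beta,\label{eq-cond}\\
\lim_{\gamma\downarrow\beta}\limsup_{N\to\infty}\P(T_\beta<\infty=T_\gamma)=0.\label{eq-cont}
\end{gather}

\noindent{\bf Step 1: proof of \eqref{eq-cond}.} We use the exploration martingale of \cite{DW} in exponential form. Capacities are taken in $U_N$. For $1\leq t<T_\beta$ put $W_t=\sum_{x\in\cA_t}\eq_{\cI_t}(x)\phi(x)$. Lemma~\ref{lem-whitney}, with $s=N$, $\Lambda=V_{\beta N}$ and $g_t=\1_{t<T_\beta}(1-p_{\cI_t})$, and Proposition~\ref{prop-key} give
\begin{equation}\label{eq-globalW}
\sum_{t\geq1}\E(W_t;t<T_\beta)\leq CN.
\end{equation}
Our observable is $X=\psi^{U_N}(\eq_{\partial V_{\gamma N}})$. For a stopping set $K$ in the square spanned by $V_{\gamma N}$, (F2) and (F4) give
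$$M_K:=\E(X\mid\cF_K)=\phi(\eq_K)-\lambda\cp K,\qquad\var(X\mid\cF_K)=\var X-\cp K.$$

Fix $t\geq1$. Let $K=\cI_{t\wedge T_\gamma}$, $K'=\cI_{T_\gamma}$ and $\delta=\cp K'-\cp K$. On $\{t<T_\beta\}$, \eqref{eq-dead} and (F4) show that
$$\phi(\eq_K)=W_t-\sum_{x\in S}\phi^-(x)\,\eq_K(x),\qquad\phi(\eq_{K'})\geq-\sum_{x\in S}\phi^-(x)\,\eq_K(x).$$
Hence $M_{K'}-M_K\geq-W_t-\lambda\delta$. Put $\theta=2|\lambda|+2$. Comparing the conditional expectations of $e^{-\theta X}$ given $\cF_K$ and $\cF_{K'}$, we obtain on $\{t<T_\beta\}$ that
$$1=\E\big(e^{-\theta(M_{K'}-M_K)-\theta^2\delta/2}\mid\cF_K\big)\leq e^{\theta W_t}\,\E(e^{-\delta}\mid\cF_K).$$
Thus $\E(1-e^{-\delta}\mid\cF_K)\leq\theta W_t$.

If in addition $T_\gamma<\infty$, then $K'$ contains a path from $\partial V_{(\beta+\gamma)N/2}$ to $\partial V_{\gamma N}$ on which $p_{K'}-p_K\geq c(\gamma)$. This function vanishes on $\partial V_N$, so $\delta\geq c(\gamma)$ by (F4). Therefore
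$$\P(t<T_\beta,\ T_\gamma<\infty)\leq C(\gamma)\,\E(W_t;t<T_\beta).$$
Summing over $t$ and using \eqref{eq-globalW} proves \eqref{eq-cond}.

\medskip\noindent{\bf Step 2: proof of \eqref{eq-cont}.} Let $\gamma$ be close to $\beta$ and let $\epsilon\in(0,1)$. Constants in this step depend on neither. Let $T'_\gamma$ be the analogue of $T_\gamma$ for $\phi+\epsilon$. By (F5),
\begin{equation}\label{eq-sprinkle}
\P(T'_\gamma<\infty=T_\gamma)=\P(T'_\gamma<\infty)-\P(T_\gamma<\infty)\leq C\epsilon.
\end{equation}
Now let $K=\cI_{T_\gamma}$, and let $K'$ be the union of $K$ and its analogue for $\phi+\epsilon$. Let $u$ and $u'$ be the conditional means of $\phi$ given $\cF_K$ and $\cF_{K'}$. Put $\Sigma=\partial V_N\cup\partial V_{(\alpha+\beta)N/2}$. Apply Lemma~\ref{lem-mean} in $O(1)$ boxes covering $\partial V_{(\alpha+\beta)N/2}$. It gives a variable $\Xi\geq1$ with $\E\,\Xi\leq C$ and $u\geq-\Xi$ on $\Sigma$.

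On the event $E=\{T_\beta<\infty=T_\gamma\}\in\cF_K$, let $\nu$ be the equilibrium measure of $\partial V_{\gamma N}$ in $U_N\setminus K$, and let $H$ be its mass. Then $\var(\phi(\nu)\mid\cF_K)=H$. Take a vertex of $K\cap\partial V_{\beta N}$. For $(\gamma-\beta)N\leq j\leq cN$, the square lattice circuit of radius $j$ around this vertex meets both $K$ and $\partial V_{\gamma N}$. It therefore carries energy at least $1/(8j)$ of the equilibrium potential. So
$$H\geq H_0:=c\log\frac1{\gamma-\beta}.$$

Run Brownian motion with initial measure $\nu$. The mass that reaches $\Sigma$ no later than $K$ is the flux into $\Sigma$ of $G_{U_N\setminus(K\cup\Sigma)}\nu$. This potential is at most $1$, and hence at most the probability of hitting $\partial V_{\gamma N}$ before $\Sigma$. So that mass is bounded by the effective conductance between $\partial V_{\gamma N}$ and $\Sigma$, which is $O(1)$. The remaining mass lands on $K\setminus S$, at points where $\phi=0$. Thus $u(\nu)\geq-C\,\Xi$ on $E$.

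If also $T'_\gamma=\infty$, then all but $O(1)$ of the mass hits $K'$ before $\partial V_N$, and it does so at points where $\phi\leq-\epsilon$. Thus $u'(\nu)\leq-\epsilon H+C$. Given $\cF_K$, the difference $u'(\nu)-u(\nu)$ has mean zero and variance at most $H$. Chebyshev's inequality yields
$$\P(E,\ T'_\gamma=\infty)\leq\P(C\,\Xi\geq\epsilon H_0/2)+\frac4{\epsilon^2H_0}\leq\frac C{\epsilon^2H_0}.$$
Add \eqref{eq-sprinkle}, let $\gamma\downarrow\beta$, and then let $\epsilon\downarrow0$.
\end{proof}

\section{Percolation of the random walk loop soup}

We use two published facts. First, the occupation field of $\mathcal L_{1/2,N}$ has the law of $\eta_N^2/2$ \cite{LeJan}. Second, given that it equals $\eta_N^2/2$, the numbers $(n_e)$ of edge traversals form a random current \cite{Werner,LW}. That is, their law is proportional to $\prod_{e=xy}|\eta_N(x)\eta_N(y)|^{n_e}/n_e!$ on configurations with even degree at every vertex.

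Following Ding and Li \cite[Section 4]{DL}, condition also on the parities of the $n_e$. The $n_e$ are then independent, and $n_{xy}>0$ with probability either $1$ or
\begin{equation}\label{eq-cosh}
1-1/\cosh|\eta_N(x)\eta_N(y)|.
\end{equation}
So, given the occupation field, the traversed edges dominate independent percolation with the parameters \eqref{eq-cosh}.

\begin{proof}[Proof of Theorem~\ref{thm-soup}]
Choose the thresholds with $\P(\zeta_e>t)=1/\cosh(t^2)$ for $t\geq0$. Given $\eta_N$, the events $\{\zeta_{xy}^2\leq|\eta_N(x)\eta_N(y)|\}$ are independent and have the probabilities \eqref{eq-cosh}. This event holds for every edge that is open for $\psi^{U_N}$. Hence the traversed edges stochastically dominate the open edges, and Proposition~\ref{prop-final}(b) with $\lambda=0$ proves the theorem for large $N$. For each of the remaining $N$, some loop covers a fixed shortest crossing with positive probability.
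\end{proof}

It remains to justify the estimate on thresholds used in the proof of Lemma~\ref{lem-cross}.

\begin{lemma}\label{lem-noise}
The bound \eqref{eq-noise} holds, uniformly in $s$ and $h$.
\end{lemma}

\begin{proof}
{\bf Step 1: harmonic measure is spread out.} We claim that each $\omega=\omega_t$ with $t<\tau$ satisfies
\begin{equation}\label{eq-spread}
\omega(Q(w,r))\leq C_*(r/r')^\kappa\,\omega(Q(w,r'))\qquad\text{for }w\in\Z^2\text{ and integers }1\leq r\leq r'\leq s.
\end{equation}
We may assume that $r'\geq100r$ and that $K=\cI_t\cup R^c$ meets $Q(w,r)$. The vertex set of $\cI_t$ is connected in $\Z^2$ and has diameter at least $2s$. So $K$ contains the vertices of a path crossing $Q(w,r')\setminus Q(w,r+1)$. The support of $\nu$ is at distance at least $3s$ from $K$, and hence lies outside $Q(w,r')$.

Let $\pi$ be the probability that Brownian motion from $\nu$ reaches $\partial Q(w,\lfloor r'/2\rfloor)$ no later than $K$. By (F3), $\omega(Q(w,r))\leq C\pi(r/r')^\kappa$. From that boundary, the motion has probability at least $c$ of making a loop around $Q(w,r'/4)$ inside $Q(w,r')$, in which case it hits $K$. So $\omega(Q(w,r'))\geq c\pi$, and \eqref{eq-spread} follows.

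\medskip\noindent{\bf Step 2: average the thresholds scale by scale.} We bound $\bar\zeta(\omega)$ simultaneously for all probability measures on $\overline R$ that satisfy \eqref{eq-spread}. Fix an integer $p>2/\kappa$ and a large integer $q$. A \emph{$k$-cell} is a square $q^k(j+[0,1)^2)$ with $j\in\Z^2$. For a cell $P$, let $3P$ be its union with its eight neighbors.

For a $0$-cell $P$, let $Z_0(P)$ be the largest threshold of an edge meeting $P$. Given $Z_k$, put $z_k=\|Z_k(P)\|_p$ and $\theta_k=9q^2z_k$; these do not depend on $P$. For a $(k+1)$-cell $P$ define
$$Z_{k+1}(P)=C_*q^{-\kappa}\sum_{k\text{-cells }P'\subset3P}(Z_k(P')-\theta_k)^+.$$
Regard $Z_k$ as a function that is constant on $k$-cells, so that $\bar\zeta\leq Z_0$. If $q^{k+1}\leq s$, then \eqref{eq-spread} gives $\omega(P')\leq C_*q^{-\kappa}\omega(3P)$ for each $k$-cell $P'$ inside a $(k+1)$-cell $P$. Exchanging the order of summation yields
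\begin{equation}\label{eq-iterate}
\int Z_k\,d\omega\leq\theta_k+\int Z_{k+1}\,d\omega.
\end{equation}

By induction, $Z_k(P')$ depends only on the edges that come within distance $2q^k$ of $P'$. So the $9q^2$ summands defining $Z_{k+1}(P)$ split into $O(1)$ families of independent variables. Let $(X_i)$ be one such family. Each $X_i$ is nonzero with probability at most $1/(9q^2)$. Hence the number $\mathcal N_i$ of nonzero terms other than $X_i$ has moments bounded independently of $q$. By H\"older's inequality and independence,
$$\E\Big(\sum_iX_i\Big)^p\leq\sum_i\E X_i^p\ \E(1+\mathcal N_i)^{p-1}\leq C_p\,q^2z_k^p.$$
Thus $z_{k+1}\leq C_pq^{2/p-\kappa}z_k\leq z_k/2$, once $q$ is large in terms of $p$.

Let $q^n\leq s<q^{n+1}$. Only $O(q^2)$ cells of level $n$ meet $\overline R$. Iterating \eqref{eq-iterate} gives
$$\bar\zeta(\omega)\leq\sum_{k<n}\theta_k+\sum_{n\text{-cells }P\text{ meeting }\overline R}Z_n(P).$$
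The right side does not depend on $\omega$ and has $L^p$ norm at most $Cq^2z_0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BGL} Y. Bi, Y. Gao and X. Li. One-arm probabilities for the two-dimensional metric-graph and discrete Gaussian free field. arXiv:2603.25400, 2026.
\bibitem{DG} J. Ding and S. Goswami. Upper bounds on Liouville first-passage percolation and Watabiki's prediction. \emph{Comm. Pure Appl. Math.} 72 (2019).
\bibitem{DL} J. Ding and L. Li. Chemical distances for percolation of planar Gaussian free fields and critical random walk loop soups. \emph{Comm. Math. Phys.} 360 (2018); arXiv:1605.04449.
\bibitem{DW} J. Ding and M. Wirth. Percolation for level-sets of Gaussian free fields on metric graphs. \emph{Ann. Probab.} 48 (2020), 1411--1435.
\bibitem{Domar} Y. Domar. On the existence of a largest subharmonic minorant of a given function. \emph{Ark. Mat.} 3 (1957).
\bibitem{GZ} Y. Gao and F. Zhang. On the chemical distance exponent for the two-sided level set of the two-dimensional Gaussian free field. \emph{ALEA} 19 (2022), 729--753.
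\bibitem{LL} G. F. Lawler and V. Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.
\bibitem{LeJan} Y. Le Jan. \emph{Markov Paths, Loops and Fields}. Lecture Notes in Mathematics 2026, Springer, 2011.
\bibitem{LS} T. Leighton and P. Shor. Tight bounds for minimax grid matching with applications to the average case analysis of algorithms. \emph{Combinatorica} 9 (1989).
\bibitem{Lupu} T. Lupu. From loop clusters and random interlacements to the free field. \emph{Ann. Probab.} 44 (2016).
\bibitem{LW} T. Lupu and W. Werner. A note on Ising random currents, Ising-FK, loop-soups and the Gaussian free field. \emph{Electron. Commun. Probab.} 21 (2016).
\bibitem{Werner} W. Werner. On the spatial Markov property of soups of unoriented and oriented loops. In \emph{S\'eminaire de Probabilit\'es XLVIII}, Springer, 2016, 481--503.
\bibitem{ZDH} J. Zhou, Z. Deng and P. Hou. Fractals of simple random walks in two dimensions: a Monte Carlo study. arXiv:2604.21341, 2026.
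\end{thebibliography}

\end{document}
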